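\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,esint,geometry}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathbf M}
\newcommand{\D}{\mathcal D}
\newcommand{\Hk}{\mathcal H^k}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\mres}{\mathbin{\llcorner}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[A shape theorem for minimal surfaces]{A shape theorem for minimal surfaces in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

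\begin{abstract}
We extend the shape theorem of first-passage percolation from paths to $k$-dimensional surfaces in $\Z^d$ with coefficients in a finite group. Almost surely, the rescaled least weight of a surface converges to the value of a deterministic Plateau problem, uniformly with respect to the prescribed boundary. For ergodic weights bounded away from zero, the optimal integrability condition is $L^{d-k+1,1}$. For independent weights with a small atom at zero and $k\ge2$, the theorem holds if and only if $\PP(t_e>s)=o(s^{-1/2})$.
\end{abstract}
\maketitle

\section{Introduction}

First-passage percolation for surfaces is the study of the random Plateau problem
\begin{equation}\label{intro:m}
m(\Gamma):=\inf\Big\{\sum_{e\in T}t_e:\ \partial T=\Gamma\Big\},
\end{equation}
where
\begin{itemize}
\item $e$ denotes a $k$-dimensional cell of the lattice $\Z^d$, with $1\le k\le d-1$,
\item the weights $t_e\ge0$ are random variables,
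\item the unknown $T$ is a finite sum of $k$-cells with coefficients in a finite abelian group, for instance $\Z_2$, and $e\in T$ means that the coefficient of $e$ is not zero,
\item $\Gamma$ is a prescribed $(k-1)$-dimensional boundary.
\end{itemize}

If $k=1$ and $\Gamma$ consists of two points, $m(\Gamma)$ is the passage time between them. The basic result of this theory is the shape theorem: almost surely, the rescaled passage times converge to a deterministic norm, uniformly with respect to the endpoints. For independent identically distributed weights, Cox and Durrett \cite{CD} identified the necessary and sufficient integrability condition
\begin{equation}\label{intro:CD}
\int_1^{\infty}\big(s^{1/2}\,\PP(t_e>s)\big)^{2d}\,\frac{ds}{s}<+\infty
\end{equation}
(see \cite{KestenAspects} for general $d$). For stationary ergodic weights, Boivin \cite{Boivin} proved the theorem when the weights belong to the Lorentz space $L^{d,1}$. This is the sharp condition in the ergodic theorem for cocycles \cite{BD} (see also \cite{Bjorklund}).

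In this paper we prove the corresponding results for every $k$. Let $m_\e$ be the version of \eqref{intro:m} on $\e\Z^d$, multiplied by $\e^k$. We say that the shape theorem holds if there is a deterministic anisotropic area, with associated Plateau value $m^g$, such that almost surely
\begin{equation}\label{intro:shape}
\lim_{\e\to0^+}\ \sup_{\Gamma}\,|m_\e(\Gamma)-m^g(\Gamma)|=0\qquad\text{for every }K>0 .
\end{equation}
Here $\Gamma$ runs over \emph{all} boundaries in $\e\Z^d$ that lie in $[-K,K]^d$ and have $(k-1)$-dimensional measure at most $K$.

We first consider stationary ergodic weights that are bounded away from zero. We prove \eqref{intro:shape} when they belong to $L^{d-k+1,1}$ (Theorem \ref{thm:ergodic}), and we show that no weaker bound on their distribution is sufficient (Theorem \ref{thm:sharp}). We then consider independent identically distributed weights, with $\PP(t_e=0)$ below a dimensional constant. For $k\ge2$ we prove that \eqref{intro:shape} holds if and only if
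\begin{equation}\label{intro:tail}
\lim_{s\to+\infty}s^{1/2}\,\PP(t_e>s)=0
\end{equation}
(Theorem \ref{thm:iid}). This condition depends neither on $d$ nor on $k$. It is strictly weaker than \eqref{intro:CD}, and it allows weights with infinite mean.

The main difficulty is that $\Gamma$ may be chosen after the weights, and may therefore pass through the most expensive parts of the lattice. The same happens with the cycles created by cutting a minimal surface. We move such a cycle through a sequence of random dyadic grids, and we truncate the weights at a different level on each grid (Lemma \ref{lem:translation}). Since the group is finite, a coarse cell is paid for only once, however many fine cells are mapped onto it. This is the reason why the exponent $d-k+1$ decreases as $k$ grows. Random deformations onto a grid go back to Federer and Fleming \cite{FF} and White \cite{WhiteDef}, and sums of deformations over dyadic scales were used by Young \cite{Young} to estimate filling volumes.

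Problem \eqref{intro:m} for surfaces was introduced by Kesten \cite{Kesten} in the case $k=2$, $d=3$. He obtained a law of large numbers for rectangles, assuming an exponential moment and a small atom at zero. In codimension one the problem is dual to a maximal flow problem, and his result was extended by Zhang \cite{Zhang} and by Rossignol and Th\'eret \cite{RT}, who removed both assumptions. Cerf and Th\'eret \cite{CT} treated the flow through a fixed domain of general shape.

Related results have been obtained in homogenisation theory. Random interfacial energies with bounded coefficients are studied in \cite{BP,CDSZ,BR}. For $k=1$, Garroni and Vermicelli \cite{GV} considered periodic energies on rectifiable currents, and Gladbach, Maas, and Portinale \cite{GMP} considered minimum-cost flows on random graphs. In arbitrary codimension, Dembin, Elboim, Hadas, and Peled \cite{DEHP} estimated the fluctuations of a different model, in which the surfaces are graphs with a quadratic elastic energy. We are not aware of a published law of large numbers for general boundaries when $1<k<d-1$, nor of a result of the form \eqref{intro:shape} for any $k\ge2$.

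Our hypotheses on small weights serve only to bound the area of minimal surfaces. They are not needed in the classical theorems for $k=1$, and we do not know whether they can be removed for $k\ge2$. We do not treat infinite coefficient groups.

Section \ref{sec:notation} collects the facts on chains and ergodic theorems that we use. Section \ref{sec:weights} defines the discrete and the continuum problems. Section \ref{sec:translation} contains the multiscale estimate. The limit integrand is constructed in Section \ref{sec:integrand}, and the matching lower bound is proved in Section \ref{sec:lower}. Sections \ref{sec:ergodic} and \ref{sec:iid} contain the results for ergodic and for independent weights.

\section{Notation and preliminaries}\label{sec:notation}

\begin{enumerate}
\item[(a)] We fix integers $1\le k<d$ and set
\[
q:=d-k,\qquad p:=d-k+1 .
\]
We also fix a non-trivial finite abelian group $G$, with the norm $|\theta|=1$ for $\theta\ne0$. The letter $C$ denotes constants that depend only on $d$ and on the mean of the random variable $\Lambda$ of Definition \ref{def:admissible}. Further dependences are indicated by subscripts.

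\item[(b)] A \emph{chain} is a compactly supported flat chain in $\R^d$ with coefficients in $G$, in the sense of \cite{Fleming}. Its mass is $\M(T)$, its restriction to a set $A$ is $T\mres A$, and its translate by $y\in\R^d$ is $T^y$. Convergence of chains refers to the flat norm. A \emph{boundary} is a chain $\Gamma=\partial T$, with $T$ a $k$-chain of finite mass. We set
\[
\Fill(\Gamma):=\inf\{\M(T):\partial T=\Gamma\}.
\]
This function is subadditive, and $\Fill(\partial T)$ is at most the flat norm of $T$. Moreover, $\Fill(\Gamma^y-\Gamma)\le|y|\M(\Gamma)$.

\item[(c)] We use the following results from \cite{Fleming} (see also \cite{WhiteRect}).

\noindent\emph{Rectifiability.} A $k$-chain $T$ of finite mass is a countable sum of disjoint Borel subsets of oriented $C^1$ manifolds, with coefficients in $G\setminus\{0\}$. We denote their union by $M_T$, the coefficient by $\theta_T(x)$, and the oriented tangent plane by $\xi_T(x)$. Then $\M(T)=\Hk(M_T)$.

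\noindent\emph{Compactness.} Chains with uniformly bounded supports, masses, and boundary masses have a convergent subsequence. The mass is lower semicontinuous.

\noindent\emph{Isoperimetry.} If $k\ge2$, then $\Fill(\Gamma)\le C\M(\Gamma)^{k/(k-1)}$. If $k=1$, then $\M(\Gamma)<1$ implies $\Gamma=0$.

\noindent\emph{Slicing.} Let $f$ be $1$-Lipschitz. If $T$ and $\partial T$ have finite mass, the integral over $s\in\R$ of the mass of $\partial(T\mres\{f<s\})-(\partial T)\mres\{f<s\}$ is at most $C\M(T)$. If $T_n\to T$ with bounded masses, then along a subsequence $T_n\mres\{f<s\}\to T\mres\{f<s\}$ for a.e.\ $s$.

\item[(d)] An \emph{$\e$-cellular} chain is a finite sum of cells of $\e\Z^d$ with coefficients in $G$. The number of its cells is $\#T$, so that $\M(T)=\e^h\#T$ in dimension $h$. The vertex of a cell $e$ with the smallest coordinates is $x_e$. The point of $\e\Z^d$ closest to $y$ is $[y]_\e$.

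\item[(e)] Let $P$ be a polyhedral chain. For a.e.\ $y$ we denote by $\D_\e P^y$ the $\e$-cellular chain whose coefficient on a cell is the intersection number of $P^y$ with the dual cell. This is the chain given by the deformation theorem \cite{WhiteDef}. The operator $\D_\e$ is additive, commutes with $\partial$ and with translations in $\e\Z^d$, and moves supports by at most $C\e$. If $P$ is $\e$-cellular, then $\D_\e P^y=P^{[y]_\e}$. If $Y$ is a translate of $[0,\e)^d$ and $\Gamma$ is a polyhedral boundary, then
\begin{equation}\label{eq:deformation}
\fint_Y\M(\D_\e P^y)\,dy\le C\M(P),\qquad
\fint_Y\Fill(\D_\e\Gamma^y-\Gamma^y)\,dy\le C\e\M(\Gamma).
\end{equation}
A simplex meets each dual cell at most once. Hence, for fixed $P$, the mass of $\D_\e P^y$ is bounded uniformly in $y$ and $\e\le1$.

\item[(f)] The group $\Z^d$ acts ergodically on a probability space $(\Omega,\PP)$ by measure-preserving maps $\tau_z$. For $h\in L^1(\Omega)$ we set $h_\e(x):=h(\tau_{\lfloor x/\e\rfloor}\omega)$. By the ergodic theorem \cite{Krengel}, almost surely
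\begin{equation}\label{eq:ergodic}
\lim_{\e\to0^+}\fint_Bh_\e\,dx=\EE h\qquad\text{for every cube }B .
\end{equation}
We also use the theorem of Akcoglu and Krengel \cite{AK}. Let $\mu_I\ge0$ be integrable random variables, indexed by the boxes $I\subset\R^k$ with integer vertices. If they are subadditive in $I$ and covariant under a measure-preserving action of $\Z^k$, then $L^{-k}\mu_{[0,L)^k}$ has almost surely a finite limit as $L\to+\infty$ in $\N$.

\item[(g)] For a random variable $\Lambda\ge0$ we set $\Lambda^*(u):=\inf\{s\ge0:\PP(\Lambda>s)\le u\}$. For $r>1$, the Lorentz space $L^{r,1}$ is defined by the condition $\int_0^1\Lambda^*(s^r)\,ds<+\infty$.
\end{enumerate}

\begin{lemma}\label{lem:polyhedral}
If $\Gamma$ is a polyhedral boundary supported in a closed cube $Q$, then $\Fill(\Gamma)$ can be computed using only polyhedral chains supported in $Q$.
\end{lemma}

\begin{proof}
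Let $\partial T=\Gamma$. By the definition of mass, there are polyhedral chains $P_n\to T$ with $\M(P_n)\to\M(T)$. By the definition of the flat norm, $\Gamma-\partial P_n=R_n+\partial V_n$, where $R_n$ and $V_n$ are polyhedral and their masses tend to zero. The nearest-point projection $\Pi$ onto $Q$ is piecewise affine and $1$-Lipschitz. It is then enough to add to $\Pi_\#(P_n+V_n)$ the cone over $\Pi_\#R_n$ with vertex in $Q$.
\end{proof}

The next lemma provides the levels at which the weights will be truncated.

\begin{lemma}\label{lem:levels}
Let $r>1$ and $0\le\Lambda\in L^{r,1}$. For $i,N\in\N$ set
\[
\lambda_i:=\Lambda^*(2^{-ir}),\qquad \Psi_N(s):=\sum_{i>N}2^{i(r-1)}(s-\lambda_i)_+,\qquad
a_N:=2^{-N}+\sum_{i>N}2^{-i}\lambda_i+\EE\Psi_N(\Lambda).
\]
Then $a_N$ is finite and tends to zero as $N\to+\infty$.
\end{lemma}

\begin{proof}
Since $\Lambda^*$ is non-increasing, $\sum_i2^{-i}\lambda_i\le2\int_0^1\Lambda^*(s^r)\,ds$. Moreover,
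\[
\sum_i2^{i(r-1)}\EE(\Lambda-\lambda_i)_+\le\sum_i2^{i(r-1)}\int_0^{2^{-ir}}\Lambda^*(u)\,du\le C_r\int_0^1u^{1/r-1}\Lambda^*(u)\,du<+\infty .\qedhere
\]
\end{proof}

\section{Random weights and surface integrands}\label{sec:weights}

To every $k$-cell $e$ of $\Z^d$ we associate a random variable $t_e\colon\Omega\to[0,+\infty)$, with $t_{e+z}(\omega)=t_e(\tau_z\omega)$ for $z\in\Z^d$. Given an $\e$-cellular $k$-chain $T$ and a set $A\subset\R^d$, we define
\[
E_\e(T,A):=\e^k\sum_{e\in T\text{ with centre in }A}t_{e/\e}.
\]
For an $\e$-cellular boundary $\Gamma$, we let $m_\e(\Gamma)$ be the infimum of $E_\e(T,\R^d)$ over all $\e$-cellular $T$ with $\partial T=\Gamma$. The function $m_\e$ is even and subadditive, and $m_1=m$. We denote by $\mathcal B_\e(K)$ the set of $\e$-cellular boundaries with $\spt\Gamma\subset[-K,K]^d$ and $\M(\Gamma)\le K$.

\begin{definition}
Let $\mathcal G$ be the class of functions $g(\theta,\xi)$, defined for $\theta\in G$ and for every oriented $k$-plane $\xi$, such that
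\begin{itemize}
\item[(g1)] $g$ is continuous in $\xi$ and subadditive in $\theta$;
\item[(g2)] $g(-\theta,\xi)=g(\theta,-\xi)=g(\theta,\xi)$;
\item[(g3)] $g(0,\xi)=0$, and $0<g(\theta,\xi)<+\infty$ for $\theta\ne0$.
\end{itemize}
For $g\in\mathcal G$ we set
\[
E^g(T):=\int_{M_T}g(\theta_T,\xi_T)\,d\Hk,\qquad m^g(\Gamma):=\inf\{E^g(T):\ \M(T)<+\infty,\ \partial T=\Gamma\}.
\]
\end{definition}

The functional $E^g$ is subadditive, and therefore
\begin{equation}\label{eq:mgLip}
|m^g(\Gamma)-m^g(\Gamma')|\le(\max g)\Fill(\Gamma-\Gamma').
\end{equation}

\begin{definition}
We say that \emph{the shape theorem holds} if there exists a deterministic $g\in\mathcal G$ such that, almost surely,
\[
\lim_{\e\to0^+}\ \sup_{\Gamma\in\mathcal B_\e(K)}|m_\e(\Gamma)-m^g(\Gamma)|=0\qquad\text{for every }K>0 .
\]
\end{definition}

The following class allows us to treat ergodic and independent weights at the same time.

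\begin{definition}\label{def:admissible}
The weights are \emph{admissible} if they satisfy the following conditions:
\begin{itemize}
\item[(w1)] there exist $r>1$, with $r\ge q$, and $\Lambda\in L^{r,1}$ such that $m(\theta\partial e)\le\Lambda(\tau_{x_e}\omega)$ for every $k$-cell $e$ of $\Z^d$ and every $\theta\in G$;
\item[(w2)] there exists $c_0>0$ such that, almost surely, for every $K$ and all sufficiently small $\e$, each $\Gamma\in\mathcal B_\e(K)$ has a minimiser $T$ for $m_\e(\Gamma)$ with $\M(T)\le c_0(m_\e(\Gamma)+\e^{1/2})$.
\end{itemize}
\end{definition}

Until the end of Section \ref{sec:lower} the weights are assumed to be admissible. For $x\in\Z^d$ we write $\Lambda(x):=\Lambda(\tau_x\omega)$. By subadditivity, every $1$-cellular $k$-chain $F$ satisfies
\begin{equation}\label{eq:trivial}
m(\partial F)\le\Lambda(F):=\sum_{e\in F}\Lambda(x_e).
\end{equation}
By \eqref{eq:ergodic} and a finite covering, the following holds almost surely. For every cube $B$ and every $K$, if $\e$ is small enough, then
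\begin{equation}\label{eq:averages}
\fint_{x+B}\Lambda_\e\le C\qquad\text{for every }x\in[-K,K]^d .
\end{equation}

Given a polyhedral boundary $\Gamma$, we set
\[
u_\e^\Gamma(y):=m_\e(\D_\e\Gamma^y).
\]
Note that $|u_\e^\Gamma-u_\e^{\Gamma'}|\le u_\e^{\Gamma-\Gamma'}$ almost everywhere.

\begin{lemma}\label{lem:average}
Almost surely, for every cube $B$ and every $K$ there exists $\e_0>0$ such that
\[
\fint_Bu_\e^\Gamma\,dy\le C\Fill(\Gamma)
\]
for every $\e<\e_0$ and every polyhedral boundary $\Gamma$ supported in $[-K,K]^d$.
\end{lemma}

\begin{proof}
Let $P$ be a polyhedral chain in $[-K,K]^d$ with $\partial P=\Gamma$. Let $Y=[0,\e)^d$, and let $Z$ be the set of $z\in\e\Z^d$ such that $z+Y$ meets $B$. For a.e.\ $y\in Y$, \eqref{eq:trivial} and \eqref{eq:averages} give
\[
\frac1{\#Z}\sum_{z\in Z}u_\e^\Gamma(y+z)\le\e^k\sum_{e\in\D_\e P^y}\frac1{\#Z}\sum_{z\in Z}\Lambda_\e(x_e+z)\le C\M(\D_\e P^y).
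\]
We average over $Y$ and apply \eqref{eq:deformation} and Lemma \ref{lem:polyhedral}.
\end{proof}

We end this section with the local description of a chain of finite mass.

\begin{lemma}\label{lem:blowup}
Let $T$ be a $k$-chain of finite mass and let $g\in\mathcal G$. For $x\in M_T$, fix an orthonormal basis whose first $k$ vectors span $\xi_T(x)$. Let $Q_s$ be the corresponding closed cube with centre $x$ and side $s$, and let $\sigma_s:=Q_s\cap(x+\xi_T(x))$, oriented by $\xi_T(x)$. Then for $\Hk$-a.e.\ $x\in M_T$, as $s\to0^+$,
\begin{gather}
\M(T\mres Q_s)=s^k+o(s^k),\qquad E^g(T\mres Q_s)=g(\theta_T(x),\xi_T(x))s^k+o(s^k),\label{eq:density}\\
\Fill\big(\partial(T\mres Q_s)-\theta_T(x)\partial\sigma_s\big)=o(s^k).\label{eq:flatness}
\end{gather}
Moreover, suppose that a family of these cubes contains arbitrarily small ones centred at almost every point of a Borel set $M\subset M_T$. Then a countable disjoint subfamily covers $\Hk$-almost all of $M$.
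\end{lemma}

\begin{proof}
By rectifiability and the density theorems, for a.e.\ $x$ there is an oriented $C^1$ manifold $\Sigma$ through $x$ such that $T\mres Q_s$ and $\theta_T(x)(\Sigma\cap Q_s)$ differ by a chain of mass $o(s^k)$. For small $s$, the set $\Sigma\cap Q_s$ is the graph over $\sigma_s$ of a function of size $o(s)$ and slope $o(1)$. This gives \eqref{eq:density}. The vertical homotopy between the boundary of this graph and $\partial\sigma_s$ gives \eqref{eq:flatness}. The last statement follows from Vitali's theorem for Hausdorff measures \cite[Theorem 1.10]{Falconer}, applied to the cubes with $s^k\le2\M(T\mres Q_s)$.
\end{proof}

\section{An estimate for translated cycles}\label{sec:translation}

For $N\in\N$ let $B_N:=[0,2^{-N-2}]^d$. Given an $\e$-cellular boundary $S$, we want to estimate
\[
\Delta_{\e,N}(S):=\fint_{B_N}m_\e\big(S^{[y]_\e}-S\big)\,dy ,
\]
the mean cost of a surface that joins $S$ to a nearby translate.

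Let $I_{\e,N}:=\{i\in\N: i>N,\ 2^{-i}\ge\e\}$. Let $r_i$ be the only number of the form $2^j\e$, with $j\in\Z$, in the interval $(2^{-i-1},2^{-i}]$. We denote by $\mathcal Q_i(S)$ the family of half-open cubes of the grid $r_i\Z^d$ whose $\ell^\infty$-distance from $\spt S$ is at most $4r_i$.

\begin{lemma}\label{lem:translation}
Almost surely, for every $K$ and $N$ there exists $\e_0>0$ such that
\begin{equation}\label{eq:translation}
\Delta_{\e,N}(S)\le C\M(S)\Big(2^{-N}+\sum_{i>N}2^{-i}\lambda_i\Big)+C\sum_{i\in I_{\e,N}}2^{iq}\sum_{Q\in\mathcal Q_i(S)}\Big(\int_Q(\Lambda_\e-\lambda_i)\,dx\Big)_+
\end{equation}
for every $\e<\e_0$, every $\e$-cellular boundary $S$ supported in $[-K,K]^d$, and every sequence $\lambda_i\ge0$.
\end{lemma}

\begin{proof}
Define $J$ by $2^J\e=r_N$. We rescale $S$ by $1/\e$ and work on $\Z^d$ until the last step.

\smallskip
\emph{Step 1: chain homotopies.} For $x,x'\in\Z$ let $[x,x']$ be the sum of the oriented edges from $x$ to $x'$. A map $\phi\colon\Z\to\Z$ induces the chain map
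\[
\phi_\#[x]=[\phi(x)],\qquad\phi_\#[x,x']=[\phi(x),\phi(x')].
\]
Given a second map $\psi$, set $h[x]=[\phi(x),\psi(x)]$ and $h=0$ on edges. Then $\partial h+h\partial=\psi_\#-\phi_\#$.

The cellular complex of $\Z^d$ is the tensor product of $d$ copies of the complex of $\Z$. Hence maps $\phi,\psi\colon\Z^d\to\Z^d$ that act coordinatewise induce chain maps, compatibly with composition. With the usual sign rule, the operator
\begin{equation}\label{eq:H}
H:=\sum_{l=1}^d\psi^1_\#\otimes\dots\otimes\psi^{l-1}_\#\otimes h^l\otimes\phi^{l+1}_\#\otimes\dots\otimes\phi^d_\#
\end{equation}
satisfies $\partial H+H\partial=\psi_\#-\phi_\#$.

\smallskip
\emph{Step 2: random grids.} We keep $\omega$ fixed and choose independent vectors $a,b_0,\dots,b_J$, with $a$ uniform in $\{0,\dots,2^J-1\}^d$ and $b_j$ uniform in $\{0,\dots,2^j-1\}^d$. The corresponding means are denoted by $\EE_a$ and $\EE_b$. Taking integer parts coordinatewise, we define
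\[
\pi_j(x):=\lfloor2^{-j}(x-a)\rfloor,\qquad\iota_j(v):=a+2^jv+b_j,\qquad\iota_j'(v):=\iota_{j+1}(\lfloor v/2\rfloor).
\]
Let $\phi_j:=\iota_j\circ\pi_j$. Then $\phi_0$ is the identity and $\phi_{j+1}=\iota'_j\circ\pi_j$. Let $S_j:=(\pi_j)_\#S$, and let $H_j$ be the homotopy \eqref{eq:H} from $\iota_j$ to $\iota'_j$. Since $S_j$ is a cycle,
\begin{equation}\label{eq:telescope}
(\phi_J)_\#S-S=\partial\sum_{j<J}H_jS_j .
\end{equation}
The image of a $(k-1)$-cell under $(\pi_j)_\#$ is a single cell with probability $2^{-j(k-1)}$, and is zero otherwise. Therefore
\begin{equation}\label{eq:count}
\EE_a\,\#S_j\le2^{-j(k-1)}\#S .
\end{equation}

\smallskip
\emph{Step 3: the cost of one homotopy.} Let $f$ be a $(k-1)$-cell. By \eqref{eq:H}, the chain $H_jf$ is a sum of at most $d$ oriented $k$-dimensional boxes, all contained in
\[
C_f:=a+2^jx_f+[-2^j,3\cdot2^j]^d .
\]
Each box has $q$ constant coordinates. Given $a$, these are independent, and each is uniformly distributed on $2^j$ or $2^{j+1}$ values. Thus a given $k$-cell belongs to the box with probability at most $2^{-jq}$. Since $S_j$ depends only on $a$, we obtain
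\[
\EE_b\,\Lambda(H_jS_j)\le C2^{-jq}\sum_{f\in S_j}\ \sum_{x\in C_f\cap\Z^d}\Lambda(x).
\]
If $f\in S_j$, every point of $C_f$ has $\ell^\infty$-distance at most $3\cdot2^j$ from $\spt S$. Each $C_f$ meets at most $C$ cubes of the grid $2^j\Z^d$, and each such cube meets at most $C$ of the sets $C_f$. Let $i\in I_{\e,N}$ be the index with $r_i=2^j\e$. Using \eqref{eq:count} and the identity $d-q-(k-1)=1$, we get
\begin{equation}\label{eq:onelevel}
\EE_a\EE_b\,\Lambda(H_jS_j)\le C2^j\lambda_i\#S+C2^{-jq}\sum_{Q\in\mathcal Q_i(S)}\Big(\sum_{x\in\Z^d,\ \e x\in Q}(\Lambda(x)-\lambda_i)\Big)_+ .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Let $F$ be the chain $\sum_{j<J}H_jS_j$ obtained when all the $b_j$ are replaced by $0$. It depends only on $a$, and by \eqref{eq:count}
\[
\EE_a\#F\le C\sum_{j<J}2^{jk}\,\EE_a\#S_j\le C2^J\#S .
\]
Put $z:=b_J$. Applying \eqref{eq:telescope} with all $b_j=0$ and translating by $z$, we find $\partial F^z=(\phi_J)_\#S-S^z$. Hence
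\[
S^z-S=\partial\Big(\sum_{j<J}H_jS_j-F^z\Big).
\]
The vector $z$ is independent of $a$ and uniform in a cube of side comparable to $2^{-N}/\e$. For small $\e$, \eqref{eq:averages} therefore gives $\EE_a\EE_b\Lambda(F^z)\le C2^J\#S$.

By \eqref{eq:trivial}, the mean of $m(S^z-S)$ is thus at most $C2^J\#S$ plus the sum over $j<J$ of the right-hand sides of \eqref{eq:onelevel}. For small $\e$, the quantity $\Delta_{\e,N}(S)$ is at most $4^d\e^k$ times this mean. Since $\e^k2^j\#S=r_i\M(S)$ and $\e^{k}2^{-jq}=r_i^{-q}\e^d$, we obtain \eqref{eq:translation}.
\end{proof}

\section{The limit integrand}\label{sec:integrand}

In this section and in the next one, convergence in measure refers to the variable $y$ and to bounded subsets of $\R^d$. In the next proof we move the base point of a cell problem by a second application of the ergodic theorem. This is a known device in stochastic homogenisation (see, for instance, \cite{CDSZ}).

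\begin{proposition}\label{prop:cell}
There exists a deterministic $g\in\mathcal G$, with $g\le C$, such that almost surely:
\begin{itemize}
\item[(i)] $u_\e^{\theta\partial\sigma}\to g(\theta,\xi)\Hk(\sigma)$ in measure, for every $\theta\in G$ and every $k$-dimensional cube $\sigma$ with oriented plane $\xi$;
\item[(ii)] $(u_\e^\Gamma-m^g(\Gamma))_+\to0$ in measure, for every polyhedral boundary $\Gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed frame.} Fix $\theta\in G$ and a linear isometry $R\colon\R^k\to\R^d$. The group $\R^d$ acts on $\widehat\Omega:=\Omega\times[0,1)^d$ by
\[
(\omega,y)\mapsto(\tau_{\lfloor y+x\rfloor}\omega,\ y+x-\lfloor y+x\rfloor),\qquad x\in\R^d,
\]
and this action preserves the product measure. By \eqref{eq:trivial}, \eqref{eq:deformation}, and Lemma \ref{lem:polyhedral},
\begin{equation}\label{eq:mean}
\int_{\widehat\Omega}u_1^\Gamma\le C\Fill(\Gamma)
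\end{equation}
for every polyhedral boundary $\Gamma$. The process $\mu_I:=u_1^{\theta\partial(RI)}$ is therefore integrable. It is subadditive, and covariant under the action of $R\Z^k$. Consequently
\[
X_L(\omega,y):=L^{-k}u_1^{\theta\partial(R[0,L]^k)}(y)
\]
converges to a finite limit $X(\omega,y)$ as $L\to+\infty$ in $\N$. Since $X_L(\omega,y+z)=X_L(\tau_z\omega,y)$ for $z\in\Z^d$, this holds for a.e.\ $(\omega,y)\in\Omega\times\R^d$.

For every $x\in\R^d$, \eqref{eq:mean} gives
\[
\int_{\widehat\Omega}|X_L(\omega,y+x)-X_L(\omega,y)|\le C|x|/L .
\]
Thus $X$ does not depend on $y$. By ergodicity it is a constant, which we denote by $\mu(\theta,R)$.

For $n\in\N$ and rational $\eta>0$, let $h^{n,\eta}(\omega)$ be the measure of the set of $y\in[0,1)^d$ such that $\sup_{L\ge n}|X_L(\omega,y)-\mu(\theta,R)|>\eta$. Then $\EE h^{n,\eta}\to0$ as $n\to+\infty$. Applying \eqref{eq:ergodic} to these countably many functions, we obtain that almost surely
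\begin{equation}\label{eq:inmeasure}
X_{L_\e}(\omega,y/\e)\to\mu(\theta,R)\quad\text{in measure, whenever }L_\e\to+\infty .
\end{equation}

\smallskip
\emph{Step 2: proof of (i).} We fix $\omega$ such that Lemma \ref{lem:average} holds, and such that \eqref{eq:inmeasure} holds for every $\theta$ and for every $R$ in a countable dense set. Let $\Gamma_{\ell,R}:=\theta\partial(R[0,\ell]^k)$. For $\ell,\ell'\le K$ we have
\[
\Fill(\Gamma_{\ell,R}-\Gamma_{\ell',R'})\le C_K(|\ell-\ell'|+|R-R'|),
\]
so Lemma \ref{lem:average} controls the difference of the corresponding functions $u_\e$. We take $L_\e=\lfloor\ell/\e\rfloor$ and compare $\ell$ with $\e L_\e$. This gives $u_\e^{\Gamma_{\ell,R}}\to\mu(\theta,R)\ell^k$ in measure for $R$ in the dense set. The same estimate shows that $\mu(\theta,\cdot)$ is Lipschitz on this set, and that the convergence holds for every $R$ with its continuous extension. A translation of the cube only shifts the variable $y$.

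If $R$ and $R'$ define the same oriented plane, then $R'[0,1]^k$ can be tiled by finitely many small cubes with frame $R$, up to a set of arbitrarily small area. Subadditivity and Lemma \ref{lem:average} give $\mu(\theta,R')\le\mu(\theta,R)$. Hence $\mu(\theta,R)=g(\theta,\xi)$ depends only on the oriented plane $\xi$, and (i) holds.

Properties (g1) and (g2) follow from the continuity of $\mu$ and from the subadditivity and evenness of $m_\e$. Lemma \ref{lem:average} gives $g\le C$. If $\theta\ne0$, projection onto the plane of $\sigma$ shows that $\Fill(\theta\partial\sigma)=\Hk(\sigma)$. By (w2),
\[
\Fill(\D_\e\theta\partial\sigma^y)\le c_0\big(u_\e^{\theta\partial\sigma}(y)+\e^{1/2}\big),
\]
and \eqref{eq:deformation} yields $g(\theta,\xi)\ge1/c_0$. Thus $g\in\mathcal G$.

\smallskip
\emph{Step 3: proof of (ii).} Let $T$ have finite mass, with $\partial T=\Gamma$, and let $\eta>0$. We apply Lemma \ref{lem:blowup} to cover $M_T$, up to a set of small measure, by finitely many disjoint cubes on which the relative errors in \eqref{eq:density} and \eqref{eq:flatness} are small. This gives $k$-dimensional cubes $\sigma_l$, with planes $\xi_l$ and coefficients $\theta_l$, such that
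\[
\sum_lg(\theta_l,\xi_l)\Hk(\sigma_l)\le E^g(T)+\eta,\qquad\Fill(\Gamma_0)\le\eta,\quad\text{where }\Gamma_0:=\Gamma-\sum_l\theta_l\partial\sigma_l .
\]
We have $u_\e^\Gamma\le\sum_lu_\e^{\theta_l\partial\sigma_l}+u_\e^{\Gamma_0}$. Since $T$ and $\eta$ are arbitrary, (ii) follows from (i) and Lemma \ref{lem:average}.
\end{proof}

\section{The lower bound}\label{sec:lower}

From now on $g$ is the integrand of Proposition \ref{prop:cell}. The next result is proved by the blow-up method of Fonseca and M\"uller \cite{FM}. Averaging over the position of the cut gains a factor $2^{-i}$ in the last term of \eqref{eq:translation}, which is why $r\ge q$ is sufficient in (w1).

\begin{proposition}\label{prop:liminf}
Almost surely the following holds. Let $\e\to0^+$ along a sequence, and let $T_\e$ be $\e$-cellular $k$-chains with bounded masses that converge to a chain $T$. If $A$ is an open set that does not meet the supports of $\partial T_\e$, then
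\[
E^g(T\mres A)\le\liminf_{\e\to0^+}E_\e(T_\e,A).
\]
\end{proposition}

\begin{proof}
Let $\lambda_i$, $\Psi_N$, and $a_N$ be given by Lemma \ref{lem:levels}. We fix $\omega$ such that the previous almost sure statements hold, together with \eqref{eq:ergodic} for all the functions $\Psi_N(\Lambda)$. We may assume that the lower limit is a finite limit, and that the measures $E_\e(T_\e,\cdot)$ converge weakly$^*$ in $A$ to a measure $\nu$.

Let $x\in M_T\cap A$ satisfy \eqref{eq:density} and \eqref{eq:flatness}, and put $\theta=\theta_T(x)$ and $\xi=\xi_T(x)$. We claim that
\begin{equation}\label{eq:claim}
g(\theta,\xi)\le\limsup_{s\to0^+}\frac{\nu(Q_s)}{s^k}.
\end{equation}
This implies the result. Indeed, for every $\eta>0$ we can then apply the covering statement of Lemma \ref{lem:blowup} to the cubes $Q_s\subset A$ with $E^g(T\mres Q_s)\le\nu(Q_s)+\eta\M(T\mres Q_s)$. We obtain $E^g(T\mres A)\le\nu(A)+\eta\M(T)$.

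\smallskip
\emph{Step 1: choice of the cut.} Fix $N\in\N$ and $\rho\in(0,1)$ with $Q_{2\rho}\subset A$. For $s\in(\rho/2,\rho)$, let $T_{\e,s}$ be the part of $T_\e$ formed by the cells with centre in $Q_s$, and let $S_{\e,s}:=\partial T_{\e,s}$. Since $T_\e$ has no boundary in $A$, every cell of $S_{\e,s}$ is a face of two cells of $T_\e$, exactly one of which has its centre in $Q_s$. In particular, it lies within distance $C\e$ of $\partial Q_s$. By Fubini's theorem,
\begin{equation}\label{eq:slices}
\int_{\rho/2}^\rho\M(S_{\e,s})\,ds\le C\M(T_\e),\qquad\int_{\rho/2}^\rho\M(T_{\e,s}-T_\e\mres Q_s)\,ds\le C\e\M(T_\e).
\end{equation}
The second inequality and the slicing property imply that
\begin{equation}\label{eq:slicesconv}
\Fill\big(S_{\e,s}-\partial(T\mres Q_s)\big)\to0\quad\text{in measure with respect to }s .
\end{equation}

Let $W_\e(s)$ be the double sum in \eqref{eq:translation} for $S=S_{\e,s}$. The cubes of $\mathcal Q_i(S_{\e,s})$ lie within distance $C2^{-i}$ of $\partial Q_s$. Hence a given point belongs to one of them only for a set of values of $s$ of measure at most $C2^{-i}$. All these cubes lie in a fixed cube $B$ of side $C$. Since $r\ge q$, for small $\e$ we get
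\begin{equation}\label{eq:W}
\int_{\rho/2}^\rho W_\e(s)\,ds\le C\sum_{i>N}2^{i(q-1)}\int_B(\Lambda_\e-\lambda_i)_+\,dx\le C\int_B\Psi_N(\Lambda_\e)\,dx\le Ca_N .
\end{equation}

Below, $C'$ denotes constants that may depend on $\rho$ and $\sup_\e\M(T_\e)$, but not on $N$ or $\e$. By \eqref{eq:slices}--\eqref{eq:W} and Markov's inequality, for small $\e$ there exists $s_\e\in(\rho/2,\rho)$ such that $S_\e:=S_{\e,s_\e}$ satisfies
\[
\M(S_\e)\le C',\qquad W_\e(s_\e)\le C'a_N,\qquad\Fill\big(S_\e-\partial(T\mres Q_{s_\e})\big)\le a_N .
\]
Passing to a subsequence, we assume that $s_\e\to s\in[\rho/2,\rho]$. By Lemma \ref{lem:translation} and \eqref{eq:flatness}, for small $\e$,
\begin{equation}\label{eq:goodcut}
\Delta_{\e,N}(S_\e)\le C'a_N,\qquad\Fill(\theta\partial\sigma_s-S_\e)\le2a_N+o(\rho^k),
\end{equation}
where the last term does not depend on $N$ or $\e$.

\smallskip
\emph{Step 2: comparison with the cell problem.} We have $\D_\e S_\e^y=S_\e^{[y]_\e}$ and $m_\e(S_\e)\le E_\e(T_\e,Q_{s_\e})$. By subadditivity, for a.e.\ $y$,
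\[
u_\e^{\theta\partial\sigma_s}(y)\le E_\e(T_\e,Q_{s_\e})+m_\e\big(S_\e^{[y]_\e}-S_\e\big)+u_\e^{\theta\partial\sigma_s-S_\e}(y).
\]
We average over $B_N$ and let $\e\to0^+$. On the left we use Proposition \ref{prop:cell}(i) and Fatou's lemma. On the right we use \eqref{eq:goodcut}, Lemma \ref{lem:average}, and the fact that $Q_s$ is closed. We obtain
\[
g(\theta,\xi)s^k\le\nu(Q_s)+C'a_N+o(\rho^k).
\]
Dividing by $s^k$ and letting $N\to+\infty$, we find that $g(\theta,\xi)\le\sup_{0<s\le\rho}s^{-k}\nu(Q_s)+o(1)$ as $\rho\to0^+$. This proves \eqref{eq:claim}.
\end{proof}

\begin{proposition}\label{prop:fixed}
Almost surely, $u_\e^\Gamma\to m^g(\Gamma)$ in measure for every polyhedral boundary $\Gamma$.
\end{proposition}

\begin{proof}
By \eqref{eq:deformation}, every sequence $\e\to0^+$ has a subsequence along which $\Gamma_\e:=\D_\e\Gamma^y\to\Gamma^y$ for a.e.\ $y$. In view of Proposition \ref{prop:cell}(ii), it is enough to prove that, for every such $y$,
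\[
m^g(\Gamma)\le\ell:=\liminf_{\e\to0^+}m_\e(\Gamma_\e).
\]
We may assume that $\ell$ is a finite limit. Let $T_\e$ be the minimisers given by (w2).

Take $h$ so large that $\spt\Gamma^y\subset(-h/2,h/2)^d$. We project $T_\e$ onto the smallest cube $[-h_\e,h_\e]^d$ with $h\le h_\e\in\e\Z$. The projected chain is $\e$-cellular, has the same boundary, has no larger mass, and agrees with $T_\e$ in $(-h,h)^d$. By compactness, a subsequence converges to a chain $T$ with $\partial T=\Gamma^y$ and $\M(T)\le c_0\ell$. We apply Proposition \ref{prop:liminf} to open sets that exhaust $(-h,h)^d\setminus\spt\Gamma^y$. Since $\Hk(\spt\Gamma^y)=0$, we get $E^g(T\mres(-h,h)^d)\le\ell$.

By slicing, there exists $s\in(h/2,h)$ such that $\partial(T\mres(-s,s)^d)=\Gamma^y+\Sigma$, with $\M(\Sigma)\le Cc_0\ell/h$. By \eqref{eq:mgLip}, we have $m^g(\Gamma)=m^g(\Gamma^y)\le\ell+C\Fill(\Sigma)$. By the isoperimetric inequality, the last term tends to zero as $h\to+\infty$.
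\end{proof}

\begin{remark}
Propositions \ref{prop:cell}(i) and \ref{prop:fixed} give $m^g(\theta\partial\sigma)=g(\theta,\xi)\Hk(\sigma)$. Thus flat cubes minimise $E^g$ among all chains with the same boundary.
\end{remark}

\section{The shape theorem for ergodic weights}\label{sec:ergodic}

We first give a sufficient condition for the convergence to be uniform with respect to the boundary.

\begin{proposition}\label{prop:criterion}
Assume that the weights are admissible and that, almost surely,
\begin{equation}\label{eq:equi}
\lim_{N\to+\infty}\ \limsup_{\e\to0^+}\ \sup_{\Gamma\in\mathcal B_\e(K)}\Delta_{\e,N}(\Gamma)=0\qquad\text{for every }K>0 .
\end{equation}
Then the shape theorem holds, with the integrand of Proposition \ref{prop:cell}.
\end{proposition}

\begin{proof}
Fix $K$, $N$, and $\delta\in(0,1)$. Let $\mathcal N$ be the set of $\delta$-cellular boundaries supported in $[-K-C,K+C]^d$. It is finite, because $G$ is finite. By \eqref{eq:deformation}, for every $\Gamma\in\mathcal B_\e(K)$ there exists $\Gamma'\in\mathcal N$ with $\Fill(\Gamma-\Gamma')\le CK\delta$. By subadditivity, for a.e.\ $y$,
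\[
|m_\e(\Gamma)-u_\e^{\Gamma'}(y)|\le m_\e\big(\Gamma^{[y]_\e}-\Gamma\big)+u_\e^{\Gamma-\Gamma'}(y).
\]
Consider the set of $y\in B_N$ such that $|u_\e^{\Gamma'}(y)-m^g(\Gamma')|\le\delta$ for all $\Gamma'\in\mathcal N$. By Proposition \ref{prop:fixed}, it fills at least half of $B_N$ when $\e$ is small. Averaging over this set, and using Lemma \ref{lem:average} and \eqref{eq:mgLip}, we obtain
\[
|m_\e(\Gamma)-m^g(\Gamma)|\le2\Delta_{\e,N}(\Gamma)+CK\delta+\delta
\]
for all small $\e$ and all $\Gamma\in\mathcal B_\e(K)$. We let $\e\to0^+$, then $N\to+\infty$, and finally $\delta\to0^+$.
\end{proof}

The following observation will be used to check (w2).

\begin{remark}\label{rem:reduced}
We call two $k$-cells adjacent if they share a $(k-1)$-face. The boundaries of different connected components of a cellular chain $T$ have no common cell. If we delete the components with zero boundary, the weight of $T$ does not increase and $\Gamma=\partial T$ does not change. The resulting \emph{reduced} chain has at most $\#\Gamma$ components, and each of them meets $\spt\Gamma$. In particular, only finitely many reduced chains have a given boundary and a given number of cells.
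\end{remark}

\begin{theorem}\label{thm:ergodic}
Let $1\le k<d$, and let the weights be stationary and ergodic. Assume that $t_e\ge c$ for some constant $c>0$, and that $t_e\in L^{d-k+1,1}$, for every $e$. Then the shape theorem holds.
\end{theorem}

\begin{proof}
Condition (w1) holds with $r=p$ and $\Lambda:=\max\{t_e:x_e=0\}$. By Remark \ref{rem:reduced}, condition (w2) holds with $c_0=1/c$. Let $\lambda_i$, $\Psi_N$, and $a_N$ be given by Lemma \ref{lem:levels}. Since now $r-1=q$, inequality \eqref{eq:translation} gives
\[
\sup_{\Gamma\in\mathcal B_\e(K)}\Delta_{\e,N}(\Gamma)\le CKa_N+C\int_{[-K-C,K+C]^d}\Psi_N(\Lambda_\e)\,dx .
\]
By \eqref{eq:ergodic}, the upper limit of the right-hand side is at most $C_Ka_N$. This proves \eqref{eq:equi}.
\end{proof}

The integrability condition in this theorem cannot be weakened.

\begin{theorem}\label{thm:sharp}
Let $Y\ge0$ be a finite random variable that does not belong to $L^{d-k+1,1}$. Then there exist stationary ergodic weights $t_e\ge1$, with $\PP(t_e>1+s)\le\PP(Y>s)$ for every $s\ge0$, such that almost surely
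\[
\limsup_{\e\to0^+}\ \sup_{\Gamma\in\mathcal B_\e(2k)}m_\e(\Gamma)=+\infty .
\]
In particular, the shape theorem fails.
\end{theorem}

\begin{proof}
\emph{Step 1: construction.} Let $\varphi(s):=Y^*(C_0s^p)$, where $C_0$ is a dimensional constant to be chosen. This function is non-increasing and is not integrable near $0$. Hence we can choose $\beta_1=1/4$, numbers $0<\beta_{j+1}\le\beta_j/2$, and increasing primes $L_j\ge24$ such that
\begin{equation}\label{eq:walls}
\sum_{n\in\N,\ \beta_{j+1}L_j<n\le\beta_jL_j}\varphi(n/L_j)\ge jL_j .
\end{equation}
Let $\Omega:=\prod_j(\Z/L_j\Z)^d$, with its Haar measure. By the Chinese remainder theorem $\Z^d$ is dense in $\Omega$, so it acts ergodically by translations.

Given $\omega=(\omega_j)_j$, a \emph{frame of order $j$} is a translate of the relative boundary of $[0,L_j]^k\times\{0\}$ by a vector congruent to $-\omega_j$ modulo $L_j$. For a $k$-cell $e$ and a frame $Z$, let $n(e,Z)$ be the largest $\ell^\infty$-distance from a vertex of $e$ to $Z$. We set
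\[
t_e:=1+\sup\varphi\big(n(e,Z)/L_j\big).
\]
The supremum runs over all $j$ and all frames $Z$ of order $j$ with $\beta_{j+1}L_j<n(e,Z)\le\beta_jL_j$. It is zero if there are none.

\smallskip
\emph{Step 2: distribution of the weights.} Let $\gamma:=(\PP(Y>s)/C_0)^{1/p}$. If $t_e>1+s$, then some frame $Z$ of order $j$ satisfies
\[
\beta_{j+1}<\gamma,\qquad1\le n(e,Z)\le\min\{\gamma,\beta_j\}L_j .
\]
For $1\le n\le L_j$, at most $Cn^pL_j^{k-1}$ lattice points lie within distance $n$ of a given frame. Since $p+k-1=d$, we obtain
\[
\PP(t_e>1+s)\le C\sum_{j:\ \beta_{j+1}<\gamma}\min\{\gamma,\beta_j\}^p\le C_1\gamma^p,
\]
where $C_1$ depends only on $d$. We choose $C_0:=C_1$. In particular, the weights are almost surely finite.

\smallskip
\emph{Step 3: the cost of a frame.} Put $L=L_j$, take a frame $Z$ of order $j$ contained in $[0,2L]^d$, and let $\Gamma$ be $Z$ with a coefficient $\theta\ne0$. After rescaling by $\e=1/L$, it belongs to $\mathcal B_\e(2k)$. We choose the origin so that $\Gamma=\theta\partial([0,L]^k\times\{0\})$, and we consider a cellular chain $T$ with $\partial T=\Gamma$.

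Let $f$ be a unit lattice cube in the variables $x_2,\dots,x_k$, contained in $[L/3,2L/3]^{k-1}$ (a point if $k=1$). There are at least $(L/4)^{k-1}$ such cubes. The cells of $T$ that are products of $f$ with an edge in the other $p$ variables define a $1$-chain in $\Z^p$, with boundary $\pm\theta([Le_1]-[0])$. For every integer $1\le n\le L/4$, this $1$-chain must contain an edge from $\{|v|_\infty=n-1\}$ to $\{|v|_\infty=n\}$. The corresponding cell $e$ of $T$ satisfies $n(e,Z)=n$. These cells are distinct for different $f$ and $n$, so \eqref{eq:walls} gives $m(\Gamma)\ge4^{1-k}jL^k$.

Since $j$ is arbitrary, and $m^g$ is bounded on the boundaries of unit cubes for every $g\in\mathcal G$, the proof is complete.
\end{proof}

\section{Independent weights}\label{sec:iid}

For independent weights and $k\ge2$, the exact condition is given by the following theorem.

\begin{theorem}\label{thm:iid}
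There exists $\pi_0>0$, depending only on $d$, with the following property. Let $2\le k<d$, and let the weights be independent and identically distributed in $[0,+\infty)$, with $\PP(t_e=0)<\pi_0$. Then the shape theorem holds if and only if
\begin{equation}\label{eq:tail}
\lim_{s\to+\infty}s^{1/2}\,\PP(t_e>s)=0 .
\end{equation}
\end{theorem}

We need three lemmas, in which the weights are always independent and identically distributed. The first is a Peierls estimate, as in \cite{Kesten}.

\begin{lemma}\label{lem:peierls}
There exists $\pi_0=\pi_0(d)>0$ such that \textup{(w2)} holds whenever $\PP(t_e=0)<\pi_0$.
\end{lemma}

\begin{proof}
The number of connected sets of $n$ cells that contain a given cell is at most $D^n$, with $D=D(d)$. Let $\pi_0:=(4D)^{-2}$, and choose $\delta>0$ with $\PP(t_e\le\delta)<\pi_0$. The probability that one of these sets has at least $n/2$ cells of weight at most $\delta$ is bounded by $D^n2^n\pi_0^{n/2}=2^{-n}$.

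By the Borel--Cantelli lemma, almost surely for large $L$, every connected set of $n\ge(\log L)^2$ cells that meets $[-L,L]^d$ has weight at least $\delta n/2$. Thus every reduced chain $T$ whose boundary $\Gamma$ lies in $[-L,L]^d$ satisfies
\[
\#T\le\frac2\delta\sum_{e\in T}t_e+(\log L)^2\,\#\Gamma .
\]
By Remark \ref{rem:reduced}, a reduced minimiser exists. Rescaling with $L=\lceil K/\e\rceil$ gives (w2).
\end{proof}

The second lemma adapts to surfaces the disjoint paths used by Cox and Durrett \cite{CD}.

\begin{lemma}\label{lem:disjoint}
Assume \eqref{eq:tail}. Then \textup{(w1)} holds with $r=q+1/2$ and with a random variable $\Lambda$ that depends only on the weights within distance $C$ of the origin and satisfies
\begin{equation}\label{eq:weak}
\PP(\Lambda>s)=o(s^{-p})\qquad\text{as }s\to+\infty .
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, we consider $e=[0,1]^k\times\{0\}$. The following $2q+2=2p$ chains have boundary $\partial e$:
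\begin{itemize}
\item the cell $e$;
\item for each of the $2q$ cells of dimension $k+1$ that contain $e$, its boundary with $e$ removed, suitably oriented;
\item the boundary of $[-1,2]^k\times[0,2]\times\{0\}$ with $e$ removed, suitably oriented.
\end{itemize}
No two of them have a common $k$-cell, and each has at most $C$ cells. Let $\Lambda$ be the least of their $2p$ total weights, maximised over the cells $e$ with $x_e=0$. Then $m(\theta\partial e)\le\Lambda$ for every $\theta$. By independence, $\PP(\Lambda>s)\le C\,\PP(t_e>s/C)^{2p}$, which gives \eqref{eq:weak}. It follows that $\Lambda\in L^{r,1}$ for every $1<r<p$.
\end{proof}

Condition \eqref{eq:weak} does not imply $\Lambda\in L^{p,1}$. To prove \eqref{eq:equi} we use independence, through a truncation argument of Fuk--Nagaev type \cite{FN}.

\begin{lemma}\label{lem:concentration}
Assume $k\ge2$ and \eqref{eq:tail}. Let $\Lambda$ be as in Lemma \ref{lem:disjoint}, let $\lambda:=3\EE\Lambda+1$, and let $\eta>0$. Almost surely, for all large $L\in2^\N$ and every family $\mathcal Q$ of disjoint dyadic cubes in $[-L,L)^d$ of side at least $1$,
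\[
\sum_{Q\in\mathcal Q}\Big(\sum_{x\in Q\cap\Z^d}(\Lambda(x)-\lambda)\Big)_+\le\eta L^k+C\eta L\,\#\mathcal Q .
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda'+\Lambda''$, where $\Lambda':=\Lambda\mathbf 1_{\{\Lambda\le\eta L\}}$. By \eqref{eq:weak},
\begin{equation}\label{eq:tailmean}
\EE\big(\Lambda\mathbf 1_{\{\Lambda>s\}}\big)=o(s^{-q}).
\end{equation}

We first estimate $\Lambda''$. Let $U:=L^{d/p}\log L$. The probability that $\Lambda(x)>U$ for some lattice point of $[-L,L)^d$ is $O((\log L)^{-p})$. Since $p\ge2$, this is summable over $L\in2^\N$. By \eqref{eq:tailmean}, the sum of $\Lambda''(x)\mathbf 1_{\{\Lambda(x)\le U\}}$ over these points has mean $o(L^k)$. Since the range of dependence is finite, its variance is $O(UL^k)$. By Chebyshev's inequality, it exceeds $\eta L^k$ with probability $O(UL^{-k})$. This is also summable, because $kp-d=(k-1)(d-k)>0$. Hence, almost surely, for large $L\in2^\N$,
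\begin{equation}\label{eq:heavy}
\sum_{x\in[-L,L)^d\cap\Z^d}\Lambda''(x)\le\eta L^k .
\end{equation}

We now estimate $\Lambda'$. Let $h:=(\log L)/(2\eta L)$, so that $\exp(h\Lambda')\le L^{1/2}$. By \eqref{eq:tailmean} and the inequality $\exp(s)\le1+s\exp(s)$, for large $L$ we have
\[
\EE\exp(h\Lambda')\le1+h\Big(3\EE\Lambda+L^{1/2}\,\EE\big(\Lambda\mathbf 1_{\{\Lambda>1/h\}}\big)\Big)\le\exp(h\lambda).
\]
If the variables $\Lambda(x)$ are independent for $x$ in a finite set $V$, it follows that
\[
\PP\Big(\sum_{x\in V}(\Lambda'(x)-\lambda)>2(d+1)\eta L\Big)\le L^{-d-1}.
\]
The lattice points of a cube can be split into at most $C$ such sets, and there are at most $CL^d$ dyadic cubes to consider. Thus, almost surely, for large $L$ each of these cubes satisfies $\sum_{x\in Q\cap\Z^d}(\Lambda'(x)-\lambda)\le C\eta L$. Together with \eqref{eq:heavy}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
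Assume \eqref{eq:tail}. The weights are admissible by Lemmas \ref{lem:peierls} and \ref{lem:disjoint}. Let $\Gamma\in\mathcal B_\e(K)$. For $i\in I_{\e,N}$ we have $\#\mathcal Q_i(\Gamma)\le C\#\Gamma\le CK\e^{1-k}$. We apply Lemma \ref{lem:concentration} with a rational $\eta>0$ and with the smallest $L\in2^\N$ that exceeds $(K+5)/\e$. For small $\e$, uniformly in $\Gamma$ and $i$, we get
\[
\sum_{Q\in\mathcal Q_i(\Gamma)}\Big(\int_Q(\Lambda_\e-\lambda)\,dx\Big)_+\le C_K\,\eta\,\e^{d-k}=C_K\,\eta\,\e^q .
\]
Since $\sum_{i\in I_{\e,N}}2^{iq}\le2\e^{-q}$, inequality \eqref{eq:translation} with $\lambda_i=\lambda$ gives
\[
\sup_{\Gamma\in\mathcal B_\e(K)}\Delta_{\e,N}(\Gamma)\le C_K(2^{-N}+\eta).
\]
As $\eta$ is arbitrary, \eqref{eq:equi} holds, and the shape theorem follows from Proposition \ref{prop:criterion}.

Assume now that \eqref{eq:tail} fails. Then there exist $c>0$ and integers $L_j\ge2^j$ such that $\PP(t_e>L_j)^{2p}\ge cL_j^{-p}$. Fix a $k$-cell $e$ with $x_e=0$, and one of its $(k-1)$-faces $f$. We call a point $x\in4\Z^d\cap[0,L_j)^d$ \emph{blocked} if all the $2p$ cells of dimension $k$ that contain $f+x$ have weight larger than $L_j$. These families of cells are disjoint for different $x$. Hence the number of blocked points is binomial, with mean at least $2c'L_j^{d-p}=2c'L_j^{k-1}$ for some $c'\in(0,1)$. Since $k\ge2$, Chebyshev's inequality and the Borel--Cantelli lemma show that, almost surely, for large $j$ there is a set $V_j$ of exactly $\lceil c'L_j^{k-1}\rceil$ blocked points.

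Let $\theta\ne0$ and $F_j:=\sum_{x\in V_j}\theta(e+x)$. Every cellular chain with boundary $\partial F_j$ has a cell containing $f+x$ for each $x\in V_j$. Therefore $m(\partial F_j)\ge c'L_j^k$. Let $\Gamma_j$ be $\partial F_j$ rescaled by $\e_j:=1/L_j$. Then $\Gamma_j\in\mathcal B_{\e_j}(2k)$ and $m_{\e_j}(\Gamma_j)\ge c'$. On the other hand $\Fill(\Gamma_j)\le\e_j^k\#V_j\le\e_j$, so that $m^g(\Gamma_j)\to0$ for every $g\in\mathcal G$. Thus the shape theorem fails.
\end{proof}

\end{document}
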